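\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true]{hyperref}
\usepackage{enumerate}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\G{\mathcal{G}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\O{\mathcal{O}}
\def\Z{\mathcal{Z}}
\def\I{\mathcal{I}}
\def\g{\mathfrak{g}}
\def\kk{\mathfrak{k}}
\def\s{\mathfrak{s}}
\def\m{\mathfrak{m}}
\def\d{\mathrm{d}}
\def\id{\mathrm{id}}
\def\tto{\rightrightarrows}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}

\title[Linearization and Extensions without Properness]{Analytic Linearization and Holomorphic Extensions without Properness}
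\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Luna slice theorem for complex analytic groupoids and stacks at points with reductive isotropy, and we show that analytic singular foliations have convergent Levi decompositions. We also show that an integrable real analytic Lie algebroid need not have an integrable holomorphic extension.
\end{abstract}

\maketitle

{
    \hypersetup{linkcolor=black}
    \setcounter{tocdepth}{1}
    \tableofcontents
}

\section{Introduction}

By the linearization theorem of Weinstein and Zung \cite{Wei02,Zung06,CS,dHF}, a proper Lie groupoid is determined near an orbit by first order data. Fernandes and Jiang \cite{FJ} proved a real analytic version for s-proper groupoids and used it to construct holomorphic extensions. They also raised two problems which lie outside the proper setting. The first is to find hypotheses under which non-proper groupoids can be analytically linearized. The second is to decide whether integrability of a real analytic Lie algebroid passes to its holomorphic extension. We solve the first problem for complex analytic groupoids, obtain a parallel result for real and complex singular foliations, and give a negative answer to the second.

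In complex geometry properness is too strong a hypothesis, since a connected compact complex group acts trivially in every holomorphic representation. The slice theorems of Luna \cite{Luna} and Snow \cite{Snow} suggest asking instead that the isotropy group be \emph{reductive}, that is, the complexification of a compact group. For algebraic stacks with affine stabilizers this leads to the local structure theorem of Alper, Hall and Rydh \cite{AHR}. The corresponding question for analytic stacks was raised by Doan \cite{Doan23}, who treated Deligne--Mumford stacks, good quotient stacks and moduli stacks of complex structures. Our first main result is the general case. It assumes no properness, no finiteness and nothing about the other isotropy groups, and the base may be singular and non-reduced.

\begin{introthm}\label{thm:A}
Let $\G\tto M$ be a complex analytic groupoid and let $x\in M$ have reductive isotropy group $G$. Then there is a $G$-invariant, locally closed, complex subspace $W\ni 0$ of the normal representation and an \'etale morphism of stacks
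\[ ([W/G],0)\to([M/\G],x) \]
which induces an isomorphism of the isotropy groups at these points.
\end{introthm}

The conclusion fails for every non-reductive linear algebraic group (Section \ref{sec:examples}). When $M$ is a manifold and $G$ is semisimple, the infinitesimal form of the statement is Zung's linearization theorem for analytic Lie algebroids \cite{Zung03}. For Lie groupoids, Theorem \ref{thm:A} yields a normal form along an entire orbit $\O$, in terms of the linear model $\N_{\G_\O}\tto\N_\O$.

\begin{introcor}\label{cor:orbit}
Let $\O$ be an embedded Stein orbit, with reductive isotropy, of a holomorphic Lie groupoid $\G$. Then there is a neighborhood $U\subset\N_\O$ of $\O$ and an \'etale morphism $\N_{\G_\O}|_U\to\G$ which is the identity on $\G_\O$ and an open embedding on objects. If $\G$ is Stein, it can be chosen to be an open embedding on arrows as well.
\end{introcor}

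Singular bases are needed for applications to deformation theory. The next result is a convergent version of Rim's formal theorem \cite{Rim}. Doan obtained local actions for compact manifolds in \cite{Doan20}; see also \cite{Doan26} for isolated singularities.

\begin{introcor}\label{cor:kuranishi}
Let $Z$ be a compact complex space and let $G\subset\Aut(Z)$ be a reductive subgroup. Then the $G$-action on $Z$ extends to a holomorphic $G$-action on a semi-universal deformation of $Z$.
\end{introcor}

The main step is to lift a compact subgroup $K$ of an isotropy group to a group of local bisections. The averaging arguments of \cite{Zung06,MT,FJ} need compact source fibers, which are not available here. We use the space of maps from $K$ to a source fiber, modulo right translation. This is an infinite dimensional version of the spaces of tuples of arrows in \cite{dHF}. The group $K$ acts on it by permuting the entries, and the inclusion of $K$ is a fixed point. A center of mass condition, in the spirit of \cite{GKR}, then cuts out an invariant subspace isomorphic to a neighborhood of $x$.

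The same idea works when there is no analytic groupoid at all. Cerveau \cite{Cer} proved that a singular foliation has a formal Levi decomposition, and Laurent-Gengoux and Ryvkin \cite{LR} extended this to formal neighborhoods of leaves. Convergence is known for Lie algebra actions \cite{Kus,GS}, and for Poisson structures and Lie algebroids \cite{Conn,Zung03}. For singular foliations it is recorded as an open problem in \cite{Zung03}; see also \cite[Section 3.5]{LLR}. Our second main result settles it.

\begin{introthm}\label{thm:B}
Let $\F$ be a real analytic or holomorphic singular foliation. Every semisimple subalgebra of the isotropy Lie algebra at a point lifts to a Lie algebra of germs of vector fields in $\F$, and these are linear in suitable analytic coordinates.
\end{introthm}

\begin{introcor}\label{cor:leaf}
A real analytic singular foliation is analytically linearizable around any embedded leaf with semisimple isotropy Lie algebra and finite fundamental group.
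\end{introcor}

Neither the leaf nor the isotropy is assumed to be compact. The smooth analogue is false already for $\mathfrak{sl}_2(\R)$ at a point \cite{GS}.

Finally, we consider holomorphic extensions. Motivated by Weinstein's program for integrating complex Lie algebroids \cite{Wei07}, Fernandes and Jiang asked whether every integrable real analytic algebroid has an integrable holomorphic extension. They showed that this holds when there is an s-proper integration. It is false in general.

\begin{introthm}\label{thm:C}
There is a polynomial Lie algebroid of rank $3$ over $\R^2$ which is integrable by a Hausdorff Lie groupoid and has no integrable holomorphic extension.
\end{introthm}

The obstruction comes from spheres in complex leaves which lie arbitrarily close to the real locus and have no real counterpart. In Section \ref{sec:extensions} we also find such spheres for a germ of Poisson structure on $\R^3$ and for a regular algebroid over a compact manifold.

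We do not prove a version of Theorem \ref{thm:A} for real groupoids with non-compact isotropy. Such a version needs further hypotheses, even when the center is compact. Indeed, if $z$ generates the center of $\widetilde{\mathrm{SL}}_2(\R)$, then the groups $(\widetilde{\mathrm{SL}}_2(\R)\times\mathbb{S}^1)/\langle(z,e^{ir})\rangle$, $r\in\R$, form a non-trivial deformation of $\mathrm{PSL}_2(\R)\times\mathbb{S}^1$.

\section{Lifting compact isotropy groups}\label{sec:lifting}

{\bf Convention.} Complex spaces are Hausdorff, and may be singular and non-reduced. A {\bf complex analytic groupoid} is a groupoid $\G\tto M$ of complex spaces whose source map is smooth, i.e., locally a projection $U\times D\to U$ with $D$ a ball. Source fibers need not be connected. A morphism of groupoids is {\bf \'etale} if it is a local isomorphism on objects and on arrows; it then presents an \'etale, not necessarily representable, morphism of stacks. Lie algebras of groups consist of right-invariant vector fields, and compact groups carry normalized Haar measure.
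\smallskip

A complex analytic groupoid has a Lie algebroid $A=\ker\d s|_M$ with anchor $\rho=\d t$. Sections $\alpha$ of $A$ correspond to right-invariant vector fields $\overrightarrow{\alpha}$ along the source fibers. We call $x$ a {\bf zero} of $\G$ if $\rho_x=0$. In that case the isotropy group $\G_x$ is open in $s^{-1}(x)$, and $g\mapsto\d_gt\circ(\d_gs)^{-1}$ is a holomorphic representation of $\G_x$ on the Zariski tangent space $N=T_xM$. This is the {\bf normal representation}.

\begin{theorem}\label{thm:lift}
Let $x$ be a zero of $\G$ and let $K\subset\G_x$ be a compact subgroup. Then some neighborhood $V$ of $x$ can be identified with a $K$-invariant closed subspace of a $K$-invariant ball $B\subset N$, with $x=0$, in such a way that there is a $C^1$ family of sections $\sigma_k:V\to\G$ of $s$, indexed by $k\in K$, with
\[ \sigma_k(x)=k,\qquad t(\sigma_k(y))=ky,\qquad \sigma_{kl}(y)=\sigma_k(ly)\,\sigma_l(y). \]
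\end{theorem}

\subsection{Families and points}

A family of morphisms, or of germs of morphisms, is said to be $C^j$ if, locally in the parameter and in local embeddings, it is induced by a $C^j$ family of holomorphic maps between open subsets of vector spaces.

Let $R$ be a finite dimensional local $\C$-algebra with maximal ideal $\m_R$. An {\bf $R$-point} of a complex space $X$ is a morphism $\operatorname{Spec}R\to X$. By Krull's intersection theorem, two morphisms which agree on all $R$-points over $x$, for all $R$, have the same germ at $x$. We will also use that any collection of identities between morphisms defined on a fixed neighborhood of $x$, each valid as germs at $x$, is valid on one smaller neighborhood. This holds because an arbitrary sum of coherent ideal sheaves is coherent.

\subsection{The space of maps}\label{sec:maps}

Let $Y(R)$ be the set of $C^1$ maps $f$ which assign to each $k\in K$ an $R$-point $f(k)$ of $\G$ over $k$, such that all the $f(k)$ have the same source $y$ and $f(1)=1_y$. We call $y$ the source of $f$. The formula
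\[ (lf)(k):=f(kl)\,f(l)^{-1} \]
defines an action of $K$ on $Y(R)$, and $lf$ has source $t(f(l))$.

Let $\g$ be the Lie algebra of $\G_x$. Choose a smooth family of germs $\chi_k:(\G,k)\to(\g,0)$, $k\in K$, such that
\[ \chi_k(\exp(a)k)=a+O(|a|^2),\qquad a\in\g. \]
Such families exist locally in $k$. The condition is affine, so a partition of unity on $K$ gives a global one. After subtracting $g\mapsto\chi_1(1_{s(g)})$ from every $\chi_k$, we can assume that $\chi_1$ vanishes on units. The germs $(s,\chi_k):\G\to M\times\g$ are isomorphisms, and their inverses $e_k$ form a smooth family. Thus the elements of $Y(R)$ are exactly the maps
\[ f(k)=e_k(y,u(k)),\qquad u\in\mathcal{U}\otimes\m_R, \]
where $y$ is an $R$-point over $x$ and $\mathcal{U}:=\{u\in C^1(K,\g):u(1)=0\}$.

\begin{definition}
The {\bf center of mass} of $f\in Y(R)$ is
\[ \mu(f):=\int_K\Ad_k^{-1}\chi_k(f(k))\,\d k. \]
We call $f$ {\bf balanced} if $\mu(lf)=\Ad_l\mu(f)$ for all $l\in K$.
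\end{definition}

The set of balanced maps is $K$-invariant, because for balanced $f$ we have $\mu(l(hf))=\Ad_{lh}\mu(f)=\Ad_l\mu(hf)$.

\begin{lemma}\label{lem:balanced}
There is a $C^1$ family of sections $\sigma_k$ of $s$, defined near $x$, such that for every $R$-point $y$ over $x$ the map $k\mapsto\sigma_k(y)$ is the unique balanced map with source $y$.
\end{lemma}

\begin{proof}
Consider the smooth family of germs on $M\times\g\times\g$
\[ F_{k,l}(y,a,b):=\chi_k\big(e_{kl}(y,a)\,e_l(y,b)^{-1}\big). \]
Computing in the group $\G_x$ gives
\[ F_{k,l}(x,a,b)=a-\Ad_kb+O(|a|^2+|b|^2). \]
Embed $(M,x)$ in $\C^n$. Using a partition of unity on $K\times K$, extend $F_{k,l}$ to a smooth family of holomorphic maps on a fixed neighborhood of $(x,0,0)$ in $\C^n\times\g\times\g$. For $(y,u)\in\C^n\times\mathcal{U}$ near $(x,0)$, put
\begin{align*}
\nu(l)&:=\int_K\Ad_k^{-1}F_{k,l}(y,u(kl),u(l))\,\d k,\\
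\mathcal{E}(y,u)(l)&:=\nu(l)-\Ad_l\nu(1).
\end{align*}
Then $\mathcal{E}$ is a holomorphic map into the Banach space $\mathcal{U}$, and $\mathcal{E}(x,0)=0$. If $(y,u)$ are the coordinates of $f\in Y(R)$, then $\nu(l)=\mu(lf)$. So $f$ is balanced if and only if $\mathcal{E}(y,u)=0$, where $\mathcal{E}$ is evaluated by its Taylor series.

For $y=x$, the part of $\nu(l)$ linear in $u$ is $\Ad_l\int_K\Ad_k^{-1}u(k)\,\d k-u(l)$. Hence $\partial_u\mathcal{E}(x,0)=-\id$, and $(y,u)\mapsto(y,\mathcal{E}(y,u))$ is a local biholomorphism. The equation $\mathcal{E}=0$ therefore has a holomorphic solution $y\mapsto u_y$, and this gives the only solution on $R$-points as well. We set $\sigma_k(y):=e_k(y,u_y(k))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lift}}

Let $f$ be the balanced map with source $y$. Then $lf$ is balanced and has source $t(\sigma_l(y))$. By uniqueness in Lemma \ref{lem:balanced},
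\[ \sigma_{kl}(y)\,\sigma_l(y)^{-1}=\sigma_k\big(t(\sigma_l(y))\big). \]
This holds on all $R$-points over $x$, hence on a neighborhood of $x$ independent of $k$ and $l$. In particular, the maps $t\circ\sigma_k$ define a $K$-action near $x$ whose differential is the normal representation.

We finish with the usual Bochner--Cartan argument. Choose an embedding $z:(M,x)\to(N,0)$ with $\d_xz=\id$. Then $z':=\int_Kk^{-1}(z\circ t\circ\sigma_k)\,\d k$ is another such embedding, and it is equivariant. It remains to restrict to a small ball for a $K$-invariant Hermitian norm. \qed

\begin{remark}
The proof also applies to smooth and to real analytic Lie groupoids, with ordinary points near $x$ in place of $R$-points. For $K=\G_x$ it proves the essential step of Zung's theorem \cite{Zung06} by one application of the implicit function theorem.
\end{remark}

\section{Analytic linearization at points with reductive isotropy}

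We now pass from $K$ to its complexification. The precise form of Theorem \ref{thm:A} is the following.

\begin{theorem}\label{thm:slice}
Let $x$ be a zero of $\G$ and let $G\subset\G_x$ be a reductive subgroup. Then there are a $G$-invariant, locally closed subspace $W\subset N$, an open set $0\in V\subset W$ with $G\cdot V=W$, and a morphism
\[ \Phi:(G\ltimes W)|_V\to\G \]
with the following properties:
\begin{enumerate}[(i)]
\item $\Phi$ identifies $(V,0)$ with an open neighborhood of $x$, and at $0$ it is the inclusion $G\subset\G_x$;
\item if $G=\G_x$, then $\Phi$ is \'etale;
\item if $G=\G_x$ and the matrix entries of a faithful holomorphic representation of $G$ extend holomorphically to $\G$, then $\Phi$ is an open embedding.
\end{enumerate}
\end{theorem}

\subsection{Construction of the morphism}

Write $G=K\exp(i\kk)$ with $K$ maximal compact, and let $V\subset B$ and $\sigma_k$ be given by Theorem \ref{thm:lift}. For $\xi\in\kk$ define a holomorphic section of $A|_V$ by
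\[ \alpha_\xi:=\left.\frac{\d}{\d r}\right|_{r=0}\sigma_{\exp(r\xi)}, \]
and extend $\C$-linearly to $\xi\in\kk_\C$. The anchor of $\alpha_\xi$ is the linear vector field $v\mapsto\xi v$. So these vector fields are tangent to $V$, and their flows preserve $V$ for as long as they stay in $B$.

We use the orbit convexity of the ball, as in \cite{Hei}. For $v\in B$ let
\[ \Omega_v:=\{g\in G:gv\in B\}. \]
For $\xi\in\kk$ the function $r\mapsto|\exp(ir\xi)v|^2$ is convex. Hence $\Omega_v=K\exp(iD_v)$ with $D_v\subset\kk$ star-shaped, and $\Omega_v$ deformation retracts onto $K$. It also follows that $gV\cap B=V\cap gB$, as complex spaces, for every $g\in G$. The translates $gV$ therefore glue to a closed invariant subspace $W$ of the open set $G\cdot B$, with $W\cap B=V$.

Let $y$ be an $R$-point of $V$ over $v$. Since $s$ is smooth, the $R$-points of $\G|_V$ with source $y$ form a complex manifold $P_y$. The $\overrightarrow{\alpha_\xi}$ induce holomorphic vector fields on $P_y$. By Theorem \ref{thm:lift}, the map $K\to P_y$, $k\mapsto\sigma_k(y)$, relates $\xi\in\kk$ to $\overrightarrow{\alpha_\xi}$; in particular it is smooth. It follows that $[\alpha_\xi,\alpha_\eta]$ and $\alpha_{[\xi,\eta]}$ agree at $y$. As $y$ is arbitrary, they are equal.

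Consequently, the vector fields $(\xi,\overrightarrow{\alpha_\xi})$, $\xi\in\kk_\C$, span a flat holomorphic connection on $\Omega_v\times P_y\to\Omega_v$. The subset
\[ \{(g,p):t(p)=gy\} \]
is a union of horizontal leaves. In this subset every path $g(r)$ in $\Omega_v$ can be lifted. Indeed, suppose that a lift $p(r)$ is defined for $r<r_0$. Let $q(r)$ solve the same right-invariant equation near $r_0$, with $q(r_0)$ the unit at $g(r_0)y$. Then, for $r_1<r_0$ close to $r_0$, the curve $q(r)q(r_1)^{-1}p(r_1)$ continues $p(r)$ past $r_0$.

These leaves are therefore covering spaces of components of $\Omega_v$. Since $K\subset\Omega_v$ is a deformation retract, the horizontal section $k\mapsto\sigma_k(y)$ extends uniquely to a horizontal, hence holomorphic, section
\[ \Phi(\cdot,y):\Omega_v\to P_y,\qquad t(\Phi(g,y))=gy. \]

These maps on $R$-points come from a morphism of complex spaces. To see this, fix an arrow $(g_0,v_0)$ and write $g_0=\exp(i\xi)k$ with $\xi\in\kk$, $k\in K$. For $\zeta\in\kk_\C$ small and $y$ over a point near $v_0$, the arrow $\Phi(\exp(\zeta)g_0,y)$ is obtained from $\sigma_k(y)$ by applying the time-one flow of $\overrightarrow{\alpha_{i\xi}}$ and then that of $\overrightarrow{\alpha_\zeta}$. This expression is a morphism in $(\zeta,y)$.

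\subsection{Proof of Theorem \ref{thm:slice}}

We first check that $\Phi$ is multiplicative. For $k\in K$ we have
\begin{equation}\label{eq:Kequiv}
\Phi(kg,y)=\sigma_k(gy)\,\Phi(g,y).
\end{equation}
Indeed, both sides are holomorphic in $g\in\Omega_v$, and they agree on $K$, which is totally real of maximal dimension and meets every component of $\Omega_v$. Now fix $g$. The maps $h\mapsto\Phi(hg,y)\Phi(g,y)^{-1}$ and $h\mapsto\Phi(h,gy)$ are horizontal sections over $\Omega_{gv}=\Omega_vg^{-1}$. They agree on $K$ by \eqref{eq:Kequiv}, so they are equal. Thus $\Phi$ is a morphism of groupoids. The holomorphic map $\Phi(\cdot,0)$ is the inclusion on $K$, hence on $G$. This proves (i).

If $G=\G_x$ then, after shrinking $B$, the map $\xi\mapsto\alpha_\xi$ trivializes $A|_V$. So $\Phi$ is a local isomorphism on each source fiber. Both source maps are smooth, and (ii) follows.

For (iii), let $E$ be a matrix-valued holomorphic function on $\G$ extending a faithful representation $\varrho$. For $p\in\G|_V$ set
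\[ \bar E(p):=\int_K\varrho(k)^{-1}E\big(\sigma_k(t(p))\,p\big)\,\d k. \]
By \eqref{eq:Kequiv}, the holomorphic function $g\mapsto\varrho(g)^{-1}\bar E(\Phi(g,v))$ on $\Omega_v$ is left $K$-invariant, hence constant. Therefore
\[ \bar E(\Phi(g,v))=\varrho(g)\,\bar E(1_v). \]
Since $\bar E(1_0)=\id$, the last factor is invertible after shrinking $B$. Then $\Phi(g,v)$ determines $v$ and $g$. An injective local isomorphism is an open embedding. \qed

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $d$ be the rank of $\rho_x$. Choose a morphism $h$ from a neighborhood of $x$ to $\C^d$ such that $h(x)=0$ and $\d h\circ\rho$ is everywhere onto, and let $T:=h^{-1}(0)$. By right-invariance $(s,h\circ t)$ is smooth, so $s:t^{-1}(T)\to M$ is smooth. Hence $\G|_T$ is a complex analytic groupoid which presents an open substack of $[M/\G]$. The point $x$ is a zero of $\G|_T$, with isotropy group $G$ and normal representation $N=T_xT\cong T_xM/\operatorname{im}\rho_x$. Since $(G\ltimes W)|_V$ presents $[W/G]$, Theorem \ref{thm:slice} gives the result.
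\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orbit}]
Choose $T$ as above with $T\cap\O=\{x\}$, and apply Theorem \ref{thm:slice} to $\G|_T$; now $V=B$. If $\G$ is Stein, the hypothesis of (iii) holds by Cartan's Theorem B.

Cover $\O$ by open sets $U_i\subset M$ carrying sections $\beta_i:U_i\to t^{-1}(V)$ of $s$, and let $q_i:=t\circ\beta_i$. Along $\O$ the maps $\beta_i\beta_j^{-1}$ take values in $G$. As $\Phi$ is \'etale and bijective over $x$, their germs along $\O$ lift uniquely through $\Phi$. After shrinking the cover, we obtain a holomorphic cocycle $g_{ij}$ with $\beta_i\beta_j^{-1}=\Phi(g_{ij},q_j)$. It defines a principal $G$-bundle $Q$ over a neighborhood $U$ of $\O$, with $Q|_\O=P:=s^{-1}(x)$. The $q_i$ define an equivariant submersion $q:Q\to N$ with zero set $P$. The formulas
\[ (z',g,z)\mapsto\beta_i(z')^{-1}\,\Phi(g,q_j(z))\,\beta_j(z),\qquad\text{where } g\,q_j(z)=q_i(z'), \]
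give an \'etale morphism $(Q\times_NQ)/G\to\G|_U$, which is injective if $\Phi$ is.

Since $\O$ is Stein, it has a Stein neighborhood and a holomorphic tubular neighborhood \cite[Chapter 3]{For}. Over the first, $Q$ has a holomorphic connection. Parallel transport along the rays of the second gives, after shrinking $U$, an equivariant retraction $\pi:Q\to P$. Shrinking once more, $(\pi,q):Q\to P\times N$ is an equivariant open embedding. It identifies $(Q\times_NQ)/G$ with a restriction of $(P\times P\times N)/G=\N_{\G_\O}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kuranishi}]
Let $\mathcal{X}\to(M,x)$ be a semi-universal deformation of $Z$ \cite{Gra74}. We can assume that it is versal at every point \cite{Bin}. The isomorphisms between its fibers are represented by a complex space $\G$ over $M\times M$, which is open in a relative Douady space \cite{Pou}. Versality says that $s$ is smooth. Semi-universality says that $x$ is a zero, and $\G_x=\Aut(Z)$. By Theorem \ref{thm:slice}, the groupoid $(G\ltimes W)|_V$ acts on $\mathcal{X}|_V$. This action glues the translates of $\mathcal{X}|_V$, over the open cover $\{gV\}$ of $W$, to a $G$-equivariant family over $W$ which extends $\mathcal{X}|_V$.
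\end{proof}

\subsection{Examples}\label{sec:examples}
The following examples show that neither the hypothesis nor the conclusion of Theorem \ref{thm:A} can be improved in the obvious ways.

\subsubsection{Non-reductive isotropy}
A non-reductive linear algebraic group $G$ has a finite dimensional representation $E$ with a cocycle $b:G\to E$ which is not a coboundary. Let $G$ act on $E\times\C$ by
\[ g(v,z)=(gv+z^2b(g),z). \]
No point with $z\ne0$ is fixed by the identity component $G^0$, since averaging over $G/G^0$ would make $b$ a coboundary. So the zeros of the action groupoid form $E^{G^0}\times\{0\}$, while those of its linear model form $E^{G^0}\times\C$. Hence the conclusion of Theorem \ref{thm:A} fails at the origin.

\subsubsection{The Tate curve}
Let $\G$ be the bundle of groups over the unit disc with fiber $\C^*/z^{\mathbb{Z}}$ at $z\neq0$ and fiber $\C^*$ at $0$. Here $\Phi$ is Tate's uniformization, which is not injective. Thus one cannot expect an open embedding in general. This example also has non-affine isotropy groups, which are excluded in the algebraic theorem of \cite{AHR}.

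\section{Analytic Levi decomposition of singular foliations}

An analytic {\bf singular foliation} is a coherent sheaf $\F$ of analytic vector fields which is closed under the bracket. Its {\bf isotropy Lie algebra} at $x$ consists of the germs in $\F$ vanishing at $x$, modulo $\m_x\F$. Near $x$, the foliation is the product of the tangent sheaf of the leaf with a foliation vanishing at $x$ \cite{Cer,AS}. It therefore suffices to prove Theorem \ref{thm:B} for the second factor.

So let $\F$ be a germ of holomorphic singular foliation on $N=\C^n$ vanishing at $0$, and let $\g=\F/\m\F$. Choose a linear section $a\mapsto X_a$ of $\F\to\g$. By Nakayama's lemma the $X_a$ generate $\F$. We write
\[ \rho(y)a:=X_a(y),\qquad a\cdot y:=\exp(X_a)(y), \]
and we denote the linear part of $X_a$ by $a_N$. In the {\bf real case}, $\F$ is the complexification of a real analytic foliation, and we take $X_a$ real for real $a$. Theorem \ref{thm:B} amounts to the following statement.

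\begin{theorem}\label{thm:levi}
Let $\s\subset\g$ be a semisimple subalgebra. There is a germ of biholomorphism $\tau$ of $(N,0)$, tangent to the identity, such that for every $\xi\in\s$ the vector field $\tau_*\xi_N$ lies in $\F$ and has class $\xi$. In the real case, if $\bar\s=\s$, then $\tau$ can be chosen real.
\end{theorem}

\subsection{The strategy}
Let $\kk$ be a compact real form of $\s$ and let $K$ be the corresponding simply connected compact group. In the real case we choose $\kk$ stable under conjugation, using a Cartan decomposition. Conjugation then induces an involution $\theta$ of $K$. The proof has three steps:
\begin{enumerate}[Step 1.]
\item Make $K$ act on $(N,0)$ up to flows of $\F$.
\item Define a $K$-invariant manifold $S\cong N$ of balanced maps $K\to N$.
\item Show that the maps in $S$ take values in leaves of $\F$.
\end{enumerate}
Step 3 has no counterpart in Section \ref{sec:lifting}. It is needed because, in the absence of a Lie groupoid, the leafwise maps do not form a manifold.

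\subsection{Actions up to flows}

\begin{definition}\label{def:family}
A {\bf family of symmetries}, parametrized by a manifold $\Lambda$, is a smooth family of germs of biholomorphisms $\psi_p$ of $(N,0)$ such that
\[ \d_y\psi_p\circ\rho(y)=\rho(\psi_p(y))\,H_p(y) \]
for some smooth family of holomorphic germs $H_p:N\to\mathrm{GL}(\g)$. Two families are {\bf equivalent} if, locally on $\Lambda$,
\begin{equation}\label{eq:equivalent}
\psi'_p(y)=c_p(y)\cdot\psi_p(y)
\end{equation}
for a smooth family of holomorphic germs $c_p:(N,0)\to(\g,0)$.
\end{definition}

This is a parametrized form of the holonomy transformations of \cite{AZ}. The properties we need are proved in Appendix \ref{app}. In the real case, given an involution $\theta$ of $\Lambda$, we call a family of maps $f_p$ {\bf symmetric} if $f_{\theta p}(\bar y)=\overline{f_p(y)}$.

\begin{proposition}\label{prop:outer}
There is a family of symmetries $(\psi_k)_{k\in K}$ and a smooth family of germs $c_{k,l}:(N,0)\to(\g,0)$ such that
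\begin{equation}\label{eq:outer}
\psi_k(\psi_l(y))=c_{k,l}(y)\cdot\psi_{kl}(y).
\end{equation}
For small $\xi\in\kk$, the family $\psi_{\exp\xi}$ is equivalent to $y\mapsto\xi\cdot y$. In the real case, $\psi$, $H$ and $c$ can be chosen symmetric.
\end{proposition}

\begin{proof}
To a path $g(t)$ in $K$ starting at $1$ associate the time-one flow of $X_{\xi(t)}$, where $\xi=\dot gg^{-1}$. By \eqref{eq:variation}, a smooth family of paths gives a family of symmetries. Concatenation of paths, after right translation, corresponds to composition.

Homotopic families of paths give equivalent families. Indeed, let $g(r,t)$ be a homotopy with fixed end points, and let $y(r,t)$ be the corresponding trajectories starting at $y$. By \eqref{eq:variation}, $\partial_ry=\rho(y(r,t))\,j$, where
\[ \partial_tj=\partial_r\xi-\gamma_{y(r,t)}(\xi,j),\qquad j(r,0)=0. \]
For $y=0$ this is the Maurer--Cartan equation, whose solution $j=(\partial_rg)g^{-1}$ vanishes at $t=1$. So $j(r,1)$ vanishes for $y=0$. Applying \eqref{eq:straighten} to the curve $r\mapsto y(r,1)$ gives the equivalence.

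Cover $K$ by finitely many open sets on which one can choose paths from $1$ to $k$ depending smoothly on $k$. As $K$ is simply connected, the resulting families are equivalent on overlaps, and Lemma \ref{lem:glue} glues them to a family $\psi$. For the same reason, $\psi_k\circ\psi_l$ is equivalent to $\psi_{kl}$, and $\psi_{\exp\xi}$ is equivalent to $y\mapsto\xi\cdot y$. Lemma \ref{lem:glue} also provides a global $c$.

In the real case we start from symmetric families on $\theta$-invariant open sets. Away from the fixed point set $K^\theta$, use pairs of disjoint sets exchanged by $\theta$. The group $K^\theta$ is connected, because $K$ is simply connected \cite[Chapter VII]{Hel}. So near $k_0\in K^\theta$ we can use a path in $K^\theta$ from $1$ to $k_0$, followed by $t\mapsto\exp(t\xi)k_0$. Finally, $H$ is made symmetric by averaging.
\end{proof}

By \eqref{eq:outer}, the maps $\d_0\psi_k$ and $H_k(0)$ are representations of $K$ on $N$ and on $\g$. We write them as $v\mapsto kv$ and $a\mapsto ka$. The first one is generated by the vector fields $\xi_N$.

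\subsection{The manifold of balanced maps}

Consider the complex Banach space
\[ \mathcal{B}:=C^1(K,N)\times C^1(K\times K,\g), \]
on which $K$ acts linearly by
\[ (h\phi)(k)=\phi(kh),\qquad (hu)(k,l)=u(kh,lh). \]
All constructions take place near the origin of $\mathcal{B}$. We write $\|\cdot\|$ for $K$-invariant $C^1$-norms and $C$ for uniform constants. For $(\phi,u)\in\mathcal{B}$ put
\[ \Theta_{k,l}(y):=u(k,l)\cdot\psi_{kl^{-1}}(y),\qquad \Delta(k,l):=\phi(k)-\Theta_{k,l}(\phi(l)). \]
The closed set $\Z:=\{\Delta=0\}$ replaces the space of maps of Section \ref{sec:maps}. By \eqref{eq:outer}, for small $y\in N$ it contains the point $z_y$ given by
\[ \phi(k)=\psi_k(y),\qquad u(k,l)=-c_{kl^{-1},l}(y). \]
This point depends holomorphically on $y$, and $z_0=0$. To define balanced maps we need three ingredients.

\subsubsection*{Transport operators}
With $J$ and $J'$ as in Lemma \ref{lem:flows}, set
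\begin{align*}
Q(k,l)&:=\d_{\phi(l)}\Theta_{k,l},\\
P(k,l)&:=J'\big(u(k,l),\psi_{kl^{-1}}(\phi(l))\big)\,H_{kl^{-1}}(\phi(l)),\\
J(k,l)&:=J\big(u(k,l),\psi_{kl^{-1}}(\phi(l))\big).
\end{align*}
Then
\begin{equation}\label{eq:intertwine}
Q(k,l)\,\rho(\phi(l))=\rho\big(\Theta_{k,l}(\phi(l))\big)\,P(k,l).
\end{equation}
Let $\mathbf{Q}$ and $\mathbf{P}$ be the integral operators on $C^1(K,N)$ and $C^1(K,\g)$ with kernels $Q$ and $P$. At the origin both kernels equal $kl^{-1}$, so there the operators are projections $\mathbf{Q}_0$ and $\mathbf{P}_0$. For an operator $T$ close to a projection, let
\[ \Pi(T):=\frac{1}{2\pi i}\oint_{|\lambda-1|=1/2}(\lambda-T)^{-1}\,\d\lambda \]
be its Riesz projection. It depends holomorphically on $T$, and it equals $T$ when $T$ is a projection.

\subsubsection*{Mean displacement}
Define $p,w\in C^1(K,\g)$ by
\[ p(k):=\int_Ku(k,l)\,\d l,\qquad w:=p-\Pi(\mathbf{P})p. \]

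\subsubsection*{Mean curvature}
By \eqref{eq:outer} and Lemma \ref{lem:flows} (ii), (iii), there is a smooth family of holomorphic maps $\kappa_{g,h}(y,a_1,a_2,a_3)\in\g$, for $g,h\in K$, such that
\begin{equation}\label{eq:kappa}
a_1\cdot\psi_g\big(a_2\cdot\psi_h(y)\big)=\kappa_{g,h}(y,a_1,a_2,a_3)\cdot\big(a_3\cdot\psi_{gh}(y)\big).
\end{equation}
It is obtained by combining, with the map $m$, the four flows given by $a_1$, $n_g(a_2,\psi_h(y))$, $c_{g,h}(y)$ and $-a_3$. Hence
\[ \kappa_{g,h}(0,a_1,a_2,a_3)=a_1+ga_2-a_3+O(|a|^2). \]
We define
\[ \kappa(k,l):=\int_K\kappa_{kl^{-1},\,lj^{-1}}\big(\phi(j),u(k,l),u(l,j),u(k,j)\big)\,\d j. \]

\smallskip
With these ingredients, let
\[ \Gamma(\phi,u)(k,l):=J(k,l)^{-1}\big(w(k)-P(k,l)w(l)+\kappa(k,l)\big). \]
This is a $K$-equivariant holomorphic map to $C^1(K\times K,\g)$ which vanishes at the origin. For $\phi=0$, the part of $w(k)-P(k,l)w(l)$ linear in $u$ is $p(k)-kl^{-1}p(l)$. The part of $\kappa(k,l)$ linear in $u$ is $u(k,l)+kl^{-1}p(l)-p(k)$. Therefore
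\begin{equation}\label{eq:dGamma}
\partial_u\Gamma(0,0)=\id.
\end{equation}

Now write $\mu(\phi):=\int_Kk^{-1}\phi(k)\,\d k$, and consider the equivariant map
\[ \Psi(\phi,u):=\Big(\mu(\phi),\ (\id-\mathbf{Q}_0)\int_K\Delta(\cdot,l)\,\d l,\ \Gamma(\phi,u)\Big) \]
with values in $N\times\ker\mathbf{Q}_0\times C^1(K\times K,\g)$. Since $\rho(0)=0$, the differential of its second component at the origin is $\phi-\mathbf{Q}_0\phi$. Also $(\mathbf{Q}_0\phi)(k)=k\mu(\phi)$. Together with \eqref{eq:dGamma}, this shows that $\Psi$ is a local biholomorphism. The {\bf manifold of balanced maps} $S$ consists of the points
\[ (\phi_v,u_v):=\Psi^{-1}(v,0,0),\qquad v\in N\text{ small}. \]
They satisfy
\begin{equation}\label{eq:S}
\phi_{hv}=h\phi_v,\qquad \phi_v(k)=kv+O(|v|^2),\qquad u_0=0.
\end{equation}

\subsection{Balanced maps are leafwise}

\begin{proposition}\label{prop:leafwise}
Near the origin, $S\subset\Z$.
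\end{proposition}

\begin{proof}
Write $\rho_k:=\rho(\phi(k))$ and $\eta(k):=\rho_kw(k)$. We study the holomorphic differential equation on $\mathcal{B}$
\begin{equation}\label{eq:flow}
\dot\phi=-\eta,\qquad \dot u=-\Gamma.
\end{equation}

\emph{The flow preserves $\Z$.} Let $a$ be the integrand in the definition of $\kappa(k,l)$. By \eqref{eq:kappa},
\[ a\cdot\Theta_{k,j}(\phi(j))=\Theta_{k,l}\big(\Theta_{l,j}(\phi(j))\big). \]
Both $\Theta_{k,j}(\phi(j))$ and the right-hand side are within $C\sup|\Delta|$ of $\phi(k)$. Thus $|a\cdot\phi(k)-\phi(k)|\le C\sup|\Delta|$. Lemma \ref{lem:flows} (iv) and integration over $j$ give
\[ |\rho_k\kappa(k,l)|\le C\sup|\Delta|. \]
Put $\rho':=\rho(\Theta_{k,l}(\phi(l)))$. Using Lemma \ref{lem:flows} (i) and then \eqref{eq:intertwine}, along the flow we find
\begin{align}
\dot\Delta(k,l)&=-\eta(k)+Q(k,l)\eta(l)+\rho'J(k,l)\Gamma(k,l)\label{eq:Deltadot}\\
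&=(\rho'-\rho_k)\big(w(k)+\kappa(k,l)\big)+\rho_k\kappa(k,l).\notag
\end{align}
Hence $\sup|\dot\Delta|\le C\sup|\Delta|$, and Gronwall's inequality proves the claim.

\emph{On $\Z$ one has}
\begin{equation}\label{eq:eta}
\|\eta\|\le C\,\|\phi\|\,\|\Gamma\|.
\end{equation}
Indeed, on $\Z$ equation \eqref{eq:intertwine} says that multiplication by $\rho(\phi)$ intertwines $\mathbf{P}$ and $\mathbf{Q}$. It then also intertwines their Riesz projections. Since $\Pi(\mathbf{P})w=0$, we get $\Pi(\mathbf{Q})\eta=0$. Near the origin $\mathbf{Q}-\Pi(\mathbf{Q})$ has norm at most $1/2$, so $\|\eta\|\le2\|\eta-\mathbf{Q}\eta\|$. On the other hand, \eqref{eq:Deltadot} vanishes on $\Z$, and integrating it over $l$ gives
\[ (\eta-\mathbf{Q}\eta)(k)=\rho_k\int_KJ(k,l)\Gamma(k,l)\,\d l. \]
As $\rho(0)=0$, this proves \eqref{eq:eta}.

\emph{The flow converges.} Along \eqref{eq:flow} we have $\dot\Gamma=-\partial_u\Gamma(\Gamma)-\partial_\phi\Gamma(\eta)$. By \eqref{eq:dGamma} and \eqref{eq:eta}, $\|\dot\Gamma+\Gamma\|\le\frac12\|\Gamma\|$ at the points of $\Z$ in a small ball. So, for as long as the trajectory starting at $z_y$ stays in this ball,
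\[ \|\dot u\|=\|\Gamma\|\le C|y|e^{-t/2},\qquad \|\dot\phi\|\le C|y|e^{-t/2}\|\phi\|. \]
For small $y$ it follows that the trajectory stays within $O(|y|)$ of the origin for all time, and that $\phi$ moves by only $O(|y|^2)$. The trajectory converges, uniformly in $y$, to a point $(\phi^y,u^y)$ of $\Z$ at which $\Gamma=0$. This point lies in $S$, with parameter
\[ v=\mu(\phi^y)=y+O(|y|^2). \]
As a uniform limit of holomorphic maps, $y\mapsto v$ is holomorphic. It is therefore a local biholomorphism, so every point of $S$ near the origin arises in this way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:levi}]
Set $\tau(v):=\phi_v(1)$. By \eqref{eq:S} and Proposition \ref{prop:leafwise}, $\tau$ is tangent to the identity and
\[ \tau(kv)=\phi_v(k)=u_v(k,1)\cdot\psi_k(\tau(v)). \]
Take $k=\exp\xi$ with $\xi\in\kk$ small. By Proposition \ref{prop:outer} and Lemma \ref{lem:flows} (ii),
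\[ \tau(\exp(\xi)v)=b(\xi,v)\cdot\tau(v), \]
where $b(\xi,\cdot)$ is a $C^1$ family of holomorphic maps with $b(\xi,0)=\xi$. Differentiating at $\xi=0$ gives
\[ \d_v\tau(\xi_N(v))=\rho(\tau(v))\,J(b(0,v),\tau(v))\,\partial_1b(0,v)\xi. \]
So $\tau_*\xi_N$ is a holomorphic combination of the $X_a$, whose coefficient at the origin is $\xi$. By $\C$-linearity the same holds for all $\xi\in\s$.

In the real case, all the data defining $\Psi$ are symmetric. Hence $\Psi$ commutes with the involutions which conjugate values and apply $\theta$ to arguments. It follows that $\tau(\bar v)=\overline{\tau(v)}$.
\end{proof}

\subsection{Linearization around leaves}

A foliation is {\bf analytically linearizable} around an embedded leaf $L$ if, in some analytic tubular neighborhood of $L$, it is locally generated by linear vector fields. We pass from a point to a leaf by means of Euler-like vector fields \cite{BLM}, which were used for singular foliations in \cite{LR,Zam}. Let $\I$ be the ideal sheaf of $L$. A vector field $E$ is Euler-like if $E|_L=0$ and $E(f)-f\in\I^2$ for all $f\in\I$.

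\begin{proof}[Proof of Corollary \ref{cor:leaf}]
Call a germ of analytic Euler-like vector field $E$ \emph{adapted} if $[E,\F]\subset\I\F$. Adapted germs form a sheaf of affine spaces on $L$, which is stable under adding sections of $\I\F$. Let $\mathcal{A}$ be its quotient by $\I\F$.

By Theorem \ref{thm:B} and Nakayama's lemma, $L$ is covered by product charts $(z,y)$, with $L=\{y=0\}$, in which $\F$ is generated by the $\partial_{z_i}$ and by linear vector fields in $y$. The Euler field in $y$ is adapted, so $\mathcal{A}$ has non-empty stalks. In such a chart, any adapted $E$ is congruent modulo $\I\F$ to a family $E_z$ of vector fields in $y$. Since $\partial_{z_i}E_z\in\I\F$, integration shows that $E$ is congruent to the constant family $E_{z_0}$. Hence $\mathcal{A}$ is locally constant. Its monodromy is a finite group of affine maps, so by averaging $\mathcal{A}$ has a global section.

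The obstruction to lifting this section to an adapted vector field lies in $H^1(L,\I\F|_L)$. This group vanishes by the real analytic Theorem B \cite{Car,Gra58}, applied to neighborhoods of $L$. So there is an adapted $E$ near $L$. By \cite{BLM}, $E$ is the Euler field of a unique germ of tubular neighborhood. This germ is analytic, since locally it is constructed as the flow of an analytic time-dependent vector field.

Finally, let $X$ be a column of local generators of $\F$. Then $[E,X]=fX$ for a matrix $f$ vanishing on $L$. Along the rays of the tubular neighborhood, the equation
\[ \frac{\d}{\d t}g(tv)=-g(tv)\,\frac{f(tv)}{t},\qquad g|_L=\id, \]
is regular at $t=0$. Its solution is analytic and satisfies $E(g)=-gf$. The generators $gX$ commute with $E$, so they are linear.
\end{proof}

\section{Holomorphic extensions of integrable algebroids}\label{sec:extensions}

A holomorphic extension of a real analytic algebroid $A\Rightarrow M$ is obtained by continuing its structure functions to a complexification of $M$. Its germ along $M$ is unique \cite{FJ}. Integrability passes to open subsets, and to the underlying real algebroid. So, to prove Theorem \ref{thm:C}, it suffices to show that one extension is non-integrable over every neighborhood of $M$.

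We use two results of \cite{CF}. First, a Lie algebroid is integrable, by a possibly non-Hausdorff groupoid, if and only if no sequence of non-zero elements of its monodromy groups converges to a point of the zero section. The monodromy groups of a leaf $L$ vanish if $\pi_2(L)=0$. Second, if the isotropy along $L$ is abelian, the monodromy group consists of the integrals, over spheres in $L$, of the curvature of a splitting of the anchor. These integrals are computed in the flat bundle of isotropy algebras.

\subsection{The algebroid}

On $\R^2$ let $q=x^2+y^2$ and $E=x\partial_x+y\partial_y$. Fix an irrational number $a>0$. Let $A$ be the trivial bundle with frame $e_1,e_2,e_3$, with anchor
\[ \rho(e_1)=\partial_x-xE,\qquad \rho(e_2)=\partial_y-yE,\qquad \rho(e_3)=0, \]
and with brackets
\[ [e_1,e_2]=xe_2-ye_1+e_3,\qquad [e_1,e_3]=-2ax\,e_3,\qquad [e_2,e_3]=-2ay\,e_3. \]
The fields $\rho(e_1),\rho(e_2)$ have determinant $1-q$, and they form a frame of the algebroid $A_0$ of vector fields tangent to the unit circle. So $A$ is the extension of $A_0$ by the trivial line bundle with flat connection and 2-cocycle
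\[ \nabla=\d+a\,\d\log(1-q),\qquad \omega=\frac{\d x\wedge\d y}{1-q}. \]
The cocycle condition is automatic, because $A_0$ has rank $2$. Theorem \ref{thm:C} follows from the next two propositions.

\begin{proposition}
$A$ is integrable by a Hausdorff Lie groupoid.
\end{proposition}

\begin{proof}
The leaves are the open disc, the circle and the exterior of the disc. They all have $\pi_2=0$, so $A$ has a source 1-connected integration $\G$. We must show that its units form a closed subset.

On $M':=\R^2-\{0\}$, with polar angle $\vartheta$, we have $\omega=\d_\nabla\beta$ for $\beta=-\d\vartheta/2a$. So $A|_{M'}$ is a semidirect product of $A_0|_{M'}$ with a line bundle. Moreover, $A_0|_{M'}$ is framed by the commuting complete vector fields $\partial_\vartheta$ and $\ell\partial_\ell$, where $\ell=\log q$. Thus the source 1-connected integration of $A|_{M'}$ is
\[ \G'=(\R^2\ltimes M')\ltimes\R\cong\R^3\times M'. \]
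The natural morphism $\G'\to\G$ is \'etale. It is bijective over $\{q\ge1\}$, since the leaves there are contained in $M'$.

On the open disc, $\omega$ has the smooth primitive $\beta+(1-q)^{-a}\d\vartheta/2a$. So there $\G$ is a semidirect product of the pair groupoid with a line bundle, and it is Hausdorff. Integrating the difference of the two primitives along loops shows that the kernel of $\G'\to\G$ consists of the units and of the elements
\[ \Big(2\pi n,\ 0,\ \epsilon\,\frac{\pi n}{a}(1-q(m))^{-a},\ m\Big),\qquad n\in\mathbb{Z},\quad 0<q(m)<1, \]
where $\epsilon$ is a fixed sign. Since $a>0$, this set is closed in $\G'$. A limit of units of $\G$ lying over $\{q\geq1\}$ lifts to a limit of elements of the kernel, so it is a unit.
\end{proof}

\begin{proposition}
Let $A_\C\Rightarrow\C^2$ be given by the same formulas as $A$. Then $A_\C$ is not integrable over any neighborhood $U$ of the closed real unit disc.
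\end{proposition}

\begin{proof}
Off the conic $q=1$, the algebroid $A_\C$ is transitive with abelian isotropy. In the flat frame $(1-q)^{-a}e_3$, the curvature is $(1-q)^{a-1}\d x\wedge\d y$.

For $n\in\mathbb{Z}$ choose a loop $r(t)$ in $\C-\{\pm1\}$, based at $0$, which stays close to the segment $[0,1]$ and winds $n$ times around $1$. Then
\[ (t,\vartheta)\mapsto r(t)(\cos\vartheta,\sin\vartheta) \]
is a sphere in $U-\{q=1\}$ through the origin. On it $q=r^2$ and $\d x\wedge\d y=\frac12\d q\wedge\d\vartheta$. The integral of the curvature is therefore
\[ \pi\int(1-q)^{a-1}\,\d q=\frac{\pi}{a}\big(1-e^{2\pi ina}\big). \]
As $a$ is irrational, these numbers are non-zero for $n\neq0$ and accumulate at $0$. So the monodromy group at the origin is not discrete.
\end{proof}

\begin{remark}
The linear Poisson manifold $A^*\cong\R^5$ is integrated by the Hausdorff symplectic groupoid $T^*\G$, and it has no integrable holomorphic extension either. Indeed, the cotangent algebroid of any such extension contains some $A_\C|_U$ as the conormal bundle of the zero section, and subalgebroids of integrable algebroids are integrable \cite{MM}.
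\end{remark}

\subsection{Further examples}
The failure can also be local, and it can occur without singularities. In the next two examples integrability is meant in the sense of \cite{CF}; we make no claim about Hausdorffness.

\subsubsection{A germ of Poisson structure}
On $\R^3$ let
\[ \{z,x\}=x,\qquad\{z,y\}=-y,\qquad\{x,y\}=5z^4, \]
with Casimir $f=xy+z^5$. The real leaves are planes, a punctured plane and a point, so this structure is integrable. The complex surface $f=c$, for $c\ne0$, has symplectic form $\pm\d z\wedge\d x/x$. Over the segment joining two roots $z_j,z_k$ of $z^5=c$, the circles $|x|=|y|$ sweep out a sphere of area $\pm2\pi i(z_k-z_j)$. For small $c$ these spheres lie in one leaf of any given neighborhood of the origin. The monodromy is the variation of the area \cite{CF04}, so it contains the elements $\frac{2\pi i}{5c}(z_k-z_j)\,\d f$. They generate a group of rank $4$ in a complex line, which cannot be discrete. Hence the holomorphic extension is not integrable near the origin.

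\subsubsection{A regular algebroid over a compact manifold}
On $\mathbb{S}^2\times\mathbb{S}^1\times\mathbb{S}^1$ let $z$ be the height function of the sphere, let $\vartheta,\varphi$ be the two angles, and put $c=\frac12\sin\varphi$. The equations
\[ \d\varphi=0,\qquad \d z=(z^2-c^2)\,\d\vartheta \]
define a regular foliation by planes, cylinders and tori. So the central extension of its tangent bundle by $c$ times the area form of $\mathbb{S}^2$ is integrable. For small imaginary $\varphi\neq0$ one has $z^2-c^2>0$ on $\mathbb{S}^2$. The graph of $\vartheta=\int\d z/(z^2-c^2)$ is then a sphere in a complex leaf, contained in $\mathbb{S}^2\times\mathbb{S}^1\times\{\varphi\}$. Its period $4\pi c$ is non-zero and tends to $0$ with $\varphi$. Hence no holomorphic extension is integrable.

\appendix

\section{Flows of singular foliations}\label{app}

We keep the notation introduced before Theorem \ref{thm:levi} and in Definition \ref{def:family}. Choose holomorphic structure functions $\gamma$, real in the real case, so that
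\[ [X_a,X_b](y)=\rho(y)\gamma_y(a,b). \]
Then $\gamma_0$ is the bracket of $\g$. If $\dot y=\rho(y)a(t)$, direct differentiation shows that
\begin{equation}\label{eq:variation}
\frac{\d j}{\d t}=b(t)-\gamma_y(a,j)\quad\Longrightarrow\quad \frac{\d}{\d t}\big(\rho(y)j\big)=\d_yX_a\big(\rho(y)j\big)+\rho(y)b(t).
\end{equation}
The right-hand equation is the variational equation for a change $b(t)$ of $a(t)$.

Parts (i)--(iii) of the next lemma are explicit forms of properties of bi-submersions \cite{AS}. Part (iv) is a version of the period bounding lemma \cite{Yor}, which was applied to singular foliations in \cite{Deb}.

\begin{lemma}\label{lem:flows}
For small $a,b\in\g$ and $y\in N$ the following hold.
\begin{enumerate}[(i)]
\item There are holomorphic maps $J,J'$ into $\mathrm{GL}(\g)$, equal to the identity for $a=0$, such that
\[ \partial_a(a\cdot y)=\rho(a\cdot y)J(a,y),\qquad \partial_y(a\cdot y)\,\rho(y)=\rho(a\cdot y)J'(a,y). \]
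\item There is a holomorphic map $m$ with $a\cdot(b\cdot y)=m(a,b,y)\cdot y$ and
\[ m(0,b,y)=b,\qquad m(a,b,y)=a+b+O(|a|^2+|b|^2). \]
\item For a family of symmetries $\psi_p$ there is a smooth family of holomorphic maps $n_p(a,y)=H_p(y)a+O(|a|^2)$ with $\psi_p(a\cdot y)=n_p(a,y)\cdot\psi_p(y)$.
\item $|\rho(y)a|\le2\,|a\cdot y-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply \eqref{eq:variation} with constant $a$. Taking $b$ constant and $j(0)=0$ defines $J(a,y)b:=j(1)$. Taking $b=0$ defines $J'(a,y)j(0):=j(1)$.

It follows from (i) that if $v(t)$ is small and $\dot z=\rho(z)v(t)$ with $z(0)=b\cdot y$, then
\begin{equation}\label{eq:straighten}
z(t)=c(t)\cdot y,\qquad\text{where }\ \dot c=J(c,y)^{-1}v(t),\quad c(0)=b.
\end{equation}
Taking $v(t)=a$ gives (ii). For (iii), apply \eqref{eq:straighten} at the point $\psi_p(y)$ to the curve $z(t)=\psi_p((ta)\cdot y)$, for which $b=0$ and $v(t)=H_p((ta)\cdot y)a$.

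For (iv), let $v(t)$ be the velocity of $(ta)\cdot y$. It satisfies $|\dot v|\le C|a||v|$. So for small $a$ we have $|v(t)-v(0)|\le\frac12|v(0)|$ on $[0,1]$, and integration gives the claim.
\end{proof}

By (ii) and (iii), equivalence of families is an equivalence relation compatible with composition. By (i), if $\psi$ is a family of symmetries and $c_p(0)=0$, then $c\cdot\psi$ is again a family of symmetries, with matrix $J'H+J\,\d c\,\rho$. Note that $H_p(0)$ is the map induced by $\psi_p$ on $\g=\F/\m\F$, so it does not depend on choices. It follows that equivalent families have the same $\d_0\psi_p$ and the same $H_p(0)$.

\begin{lemma}\label{lem:glue}
\begin{enumerate}[(i)]
\item If $\psi$ and $\psi'$ are equivalent, then \eqref{eq:equivalent} holds with one family $c$ defined on all of $\Lambda$.
\item Given families on a finite open cover of $\Lambda$ which are equivalent on overlaps, there is a family on $\Lambda$ equivalent to each of them.
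\end{enumerate}
In the real case, if the open sets are $\theta$-invariant and the given families are symmetric, then the resulting families can be chosen symmetric.
\end{lemma}

\begin{proof}
We first construct a barycenter. Given small $c_1,\dots,c_r\in\g$, small $y$, and weights $\lambda_i\ge0$ with sum $1$, consider
\[ T(b):=m\Big(\sum_i\lambda_i\,m(c_i,-b,b\cdot y),\ b,\ y\Big). \]
Up to terms of second order in $b$ and the $c_i$, this equals $\sum_i\lambda_ic_i$. So $T$ is a contraction of a small ball. Its fixed point $b_*$ depends smoothly on the weights and holomorphically on $(c_i,y)$, and it vanishes if all $c_i=0$. It does not depend on the ordering of the terms or on terms of weight zero. In the real case it commutes with conjugation.

Suppose that all the points $c_i\cdot y$ equal the same point $z$. We claim that $b_*\cdot y=z$. If $b\cdot y=z$, then each $d_i:=m(c_i,-b,z)$ satisfies $d_i\cdot z=z$. By Lemma \ref{lem:flows} (iv), $\rho(z)d_i=0$. This condition is linear, so $(\sum_i\lambda_id_i)\cdot z=z$, and hence $T(b)\cdot y=z$. Iterating $T$ from $b=c_1$ proves the claim.

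For (i), take the barycenter of local solutions of \eqref{eq:equivalent}, at the point $\psi_p(y)$, with weights given by a partition of unity on $\Lambda$. In the real case, take in addition the barycenter of $c_p(y)$ and $\overline{c_{\theta p}(\bar y)}$ with equal weights.

For (ii), by induction it suffices to glue two families $\psi$ and $\psi'$, defined on open sets $O$ and $O'$. Write $\psi'=c\cdot\psi$ on $O\cap O'$, using (i). Let $\lambda,\lambda'$ be a partition of unity on $O\cup O'$ subordinate to $O,O'$, chosen $\theta$-invariant in the real case. The family $(\lambda'c)\cdot\psi$ equals $\psi$ where $\lambda'=0$ and equals $\psi'$ where $\lambda=0$. So it extends to $O\cup O'$.
\end{proof}

\end{document}
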